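\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\LL}{{\mathbb{L}}}
\newcommand{\DD}{{\mathbb{D}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bB}{{\mathbf{B}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\ab}{{\mathbf{a}}}
\newcommand{\cc}{{\mathfrak{C}}}
\newcommand{\fD}{{\mathfrak{D}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Uch}{\operatorname{Uch}}
\newcommand{\Hom}{\operatorname{Hom}}
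\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cores}{\operatorname{cor}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{abschnitt}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On the Schur indices of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kottwitz' involution module records the Frobenius--Schur indicators of the
unipotent characters of a finite reductive group, that is, the real local
invariants of their Brauer classes. We determine all local invariants of all
irreducible characters of $\bG(\F_q)$, for every connected reductive group
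$\bG$ and every $q$. The main result says that Lusztig's Jordan decomposition
of characters is defined over $\Q$, up to one explicit $2$-cocycle for each
Lusztig series. It leads to a closed formula for the division algebras in the
rational group algebra of $\bG(\F_q)$. For example, all Schur indices of
$F_4(q)$ equal $1$, and the only exceptions for $E_8(q)$ come from the two
cuspidal unipotent characters of type $E_7$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $\bG$ be a connected reductive group over a finite field $\F_q$ of
characteristic $p$, and let $G=\bG(\F_q)$. A character $\chi\in\Irr(G)$ occurs
in a unique simple $\Q G$-module, whose endomorphism ring is a central
division algebra over the field of values $\Q(\chi)$. We write $[\chi]$ for
the Brauer class of this algebra. Its order is the Schur index of $\chi$, and
its local invariants tell us over which number fields $\chi$ can be realised.
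Previous work on these invariants goes in three directions.
\begin{itemize}
\item[(1)] The invariant at a real place is the Frobenius--Schur indicator.
By Lusztig--Vogan \cite{LV} and Geck--Malle \cite{gema}, the Fourier transform
of the indicators of the unipotent characters gives the decomposition of
Kottwitz' involution module \cite{Ko}. Kottwitz' conjecture, whose proof was
completed in \cite{boge}, \cite{Ge12}, \cite{geha}, ties this module to
Kazhdan--Lusztig cells.
\item[(2)] For unipotent characters, the invariants at the finite places were
studied by Ohmori \cite{Oh96}, Lusztig \cite{Lu02} and Geck \cite{Ge03},
\cite{Ge05}.
\item[(3)] Beyond unipotent characters, the Schur indices are known for
$\mathrm{GL}_n(q)$ \cite{Ze}, for $\mathrm{SL}_n(q)$ \cite{Tu} and for some
groups of small rank \cite{Gow76}, \cite{Oh85}; see \cite{Oh88} for regular
and semisimple characters. Indicators are known for several further families
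\cite{Gow85}, \cite{TV}, \cite{Vi20}. The problem is recorded as open in
\cite{Vi09} even for the unitary groups.
\end{itemize}

In this paper we determine $[\chi]$ for every $\chi$, with no condition on
$\bG$ or $q$. To describe the answer, assume first that $\bG$ has connected
centre. Lusztig's Jordan decomposition \cite{LuB} attaches to $\chi$ a
semisimple parameter $s$ and a unipotent character $\psi$ of a group
$\bH(\F_q)$ depending on $s$. The field $K=\Q(\chi)$ is known from
Srinivasan--Vinroot \cite{SV}. Its absolute Galois group acts on the Dynkin
diagram of $\bH$, and we shall prove that
\begin{center}
\fbox{$\displaystyle [\chi]=\beta_s+r(\psi)\,\fD+\sum_j\cores_{K_j/K}
\Bigl((\kappa_j,\omega_j)+\bigl(\gamma_j,q_j^{a_j+A_j}\bigr)\Bigr).$}
\end{center}
Here $\beta_s$ is an explicit class given by the central character, $\fD$ is
the class of the quaternion algebra ramified at $p$ and $\infty$, and
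$r(\psi)$ is the semisimple $\F_q$-rank of the cuspidal support of $\psi$. The
sum runs over the Galois orbits of $\F_q$-simple factors of $\bH$. Its terms
are cyclic algebras made from the eigenvalue of Frobenius and the degree
polynomial of the corresponding factor of $\psi$. For a group with
disconnected centre, the same formula is applied to a regular embedding and
read in a larger cohomology group; it then gives both the fields of values and
the Brauer classes. The Suzuki and Ree groups are not of the form $\bG(\F_q)$
and are not treated here.

Section~\ref{sec:brauer} introduces these cohomology groups and states the
main result, Theorem~\ref{maint}, which compares the classes of $\chi$ and
$\psi$. The diagram automorphisms of the quasi-split form of Kottwitz'
conjecture appear here even when $\bG$ is split.

Our starting point is Lusztig's description of the representations of $G$ by
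twisted categorical centres \cite{Lu17}, together with the endoscopic
equivalence of Lusztig and Yun \cite{LY}. These give a Jordan decomposition at
the level of categories over $\overline{\Q}_\ell$; see also Eteve \cite{Et}.
An $\ell$-adic equivalence by itself gives no information at $p$ or at
infinity. In Section~\ref{sec:motives} we therefore lift the relevant functors
to Chow motives, and keep track of the Galois action and of duality.

In Section~\ref{sec:cells} we cut these functors down to a two-sided cell and
prove Theorem~\ref{maint} one place at a time. We use $\ell$-adic cohomology
at $\ell\neq p$, crystalline cohomology at $p$, and the hard Lefschetz theorem
at infinity. The use of the Hasse principle goes back to Lusztig \cite{Lu02},
and the idea of reading the invariant at $p$ from a motive is due to Milne
(see \cite{Lu02}). This part of the paper requires no case-by-case analysis.

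Section~\ref{sec:unip} evaluates the class of $\psi$ and deduces the above
formula. Finally, Section~\ref{sec:exc} works out all Schur indices of
$G_2(q)$, $F_4(q)$ and $E_8(q)$.

We write cohomology groups additively and cocycles multiplicatively. Our
general reference for the characters of finite reductive groups is
\cite{GMbook}.

\section{Brauer classes and Lusztig series} \label{sec:brauer}

Let $k=\overline{\F}_p$. From now on, $\bG$ is a connected reductive group
over $k$ with \emph{connected centre}, and $F$ is the Frobenius map of an
$\F_q$-structure. We fix an $F$-stable closed connected subgroup $\bG_0$
containing the derived subgroup. Every connected reductive group over $\F_q$
arises as such a $\bG_0$; see \cite[\S 1.7]{GMbook}. We write $G=\bG^F$ and
$G_0=\bG_0^F$.

Let $E\subseteq\C$ be a cyclotomic field which is large enough to contain the
roots of unity used below, and to split $\fD$ and the finite groups which
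occur. Set
\[ \Lambda=\Hom(G/G_0,E^\times)\qquad\mbox{and}\qquad
\cA=\Lambda\rtimes\Gal(E/\Q).\]
An element $a=(\lambda_a,\sigma_a)$ of $\cA$ acts on $E$ by $\sigma_a$ and on
$\Irr(G)$ by $\chi\mapsto\lambda_a\cdot\sigma_a(\chi)$.

\begin{defn} \label{defclass}
Let $\chi\in\Irr(G)$ be afforded by the $EG$-module $V_\chi$, and let
$\cA_\chi$ be its stabiliser. For $a\in\cA_\chi$, there is a
$\sigma_a$-semilinear bijection $J_a$ of $V_\chi$, unique up to a scalar, with
\[ gJ_a=\lambda_a(g)\,J_ag\qquad\mbox{for all $g\in G$}.\]
Hence $J_aJ_b=c_\chi(a,b)J_{ab}$ for a $2$-cocycle $c_\chi$. We denote its
class by $\br{\chi}\in H^2(\cA_\chi,E^\times)$.
\end{defn}

\begin{lem} \label{endo}
We have $\End_{\Q G_0}(V_\chi)=\bigoplus_{a\in\cA_\chi}EJ_a$, the crossed
product of $E$ and $\cA_\chi$ defined by $\br{\chi}$.
\end{lem}

\begin{proof}
A $\Q$-linear endomorphism is uniquely a sum of $\sigma$-semilinear maps, where
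$\sigma$ runs over $\Gal(E/\Q)$. The abelian group $G/G_0$ acts by conjugation
on the $E$-space of $\sigma$-semilinear maps which commute with $G_0$. By
Schur's Lemma, the $\lambda$-eigenspace is $EJ_{(\lambda,\sigma)}$ if
$(\lambda,\sigma)\in\cA_\chi$, and is zero otherwise.
\end{proof}

The simple factors of this algebra correspond to the Galois orbits of the
constituents $\chi_0$ of $\chi|_{G_0}$. The factor belonging to $\chi_0$ has
centre $\Q(\chi_0)$ and Brauer class $[\chi_0]$. So our task is to find
$\br{\chi}$. If $\bG_0=\bG$, then simply $\br{\chi}=[\chi]$.

\begin{abschnitt} \label{series}
Fix an $F$-stable maximal torus $\bT$ in an $F$-stable Borel subgroup $\bB$,
with Weyl group $W$, roots $\Phi$ and positive roots $\Phi^+$. Let $n$ be prime
to $p$ and divisible by all $|\bT^{wF}|$. As semisimple parameters we use the
Kummer local systems $s$ on $\bT$ of order dividing $n$; they correspond to the
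characters $\bT[n]\rightarrow E^\times$. There are natural actions of $W$, $F$
and $\cA$ on these parameters. Here $\lambda\in\Lambda$ acts by tensoring with
the local system $z_\lambda$ given by the Lang covering of $\bG/\bG_0$. The
action of $\cA$ commutes with those of $W$ and $F$.

Fix $s$ whose $W$-orbit is $F$-stable. Let $\Phi_s$ be the set of roots
$\alpha$ such that $s$ is trivial on the coroot $\alpha^\vee$, and let
$\Phi_s^+=\Phi_s\cap\Phi^+$. Since the centre is connected, the stabiliser
$W_s$ is the Weyl group of $\Phi_s$; see \cite[5.13]{DL}. So there is a unique
$w_1\in W$ such that $F_1=w_1F$ fixes $s$ and $\Phi_s^+$. For $y\in W_s$, let
$R_y(s)$ be the Deligne--Lusztig character defined by $s$ and the torus of type
$yw_1$. The constituents of the $R_y(s)$ form the Lusztig series $\cE(G,s)$.

Let $\bH$ be the pinned reductive group with maximal torus $\bT$ and positive
roots $\Phi_s^+$. We extend $F_1$ to a Frobenius map of $\bH$ which respects
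the pinning, and let $\Uch(H)$ be the set of unipotent characters of
$H=\bH^{F_1}$.

Let $\cA_s$ be the stabiliser in $\cA$ of the orbit $Ws$. For $a\in\cA_s$,
there is a unique $d_a\in W$ with
\[ d_aa(s)=s\qquad\mbox{and}\qquad d_a(\Phi_s^+)=\Phi_s^+.\]
By uniqueness, $a\mapsto d_a$ is a homomorphism and $d_a$ commutes with $F_1$.
We extend $d_a$ to a pinned automorphism of $\bH$. Then $\cA_s$ acts on
$\Uch(H)$ by $\psi\mapsto\sigma_a\circ\psi\circ d_a^{-1}$. We define a cocycle
$c_\psi$ and a class $\br{\psi}\in H^2(\cA_\psi,E^\times)$ as before, using
$\sigma_a$-semilinear bijections $J_a$ of $V_\psi$ with $J_ah=d_a(h)J_a$ for
$h\in H$.
\end{abschnitt}

\begin{rem} \label{diamond}
If $\sigma_a$ is complex conjugation, then $a^2=1$. So $d_a$ induces a diagram
automorphism $\diamond$ of $W_s$ with $\diamond^2=1$. This is the setting of
twisted involutions studied in \cite{Ko}, \cite{Ge12}.
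\end{rem}

\begin{exmp} \label{regular}
The series $\cE(G,s)$ contains a unique constituent $\chi_s$ of the
Gelfand--Graev character, and $\cA_s$ fixes it. We compute its class by the
method of Gow \cite{Gow76}, Ohmori \cite{Oh88} and Prasad \cite{Pr}. Let
$\zeta_s$ be the central character of the series. If $\sigma_a$ raises $p$th
roots of unity to the power $e\in\F_p^\times$, choose $t_a\in\bT^F$ with
$\alpha(t_a)=e^{-1}$ for all simple roots $\alpha$. This is possible because the
centre is connected.

Let $v\in V_{\chi_s}$ be an eigenvector of the unipotent radical of $\bB^F$ for
a non-degenerate linear character $\nu$; it is unique up to a scalar. Both
$J_av$ and $t_av$ are eigenvectors for $\nu^e$, so we may normalise $J_a$ by
$J_av=t_av$. Then $J_aJ_bv=\lambda_a(t_b)^{-1}t_bt_av$. Thus $\br{\chi_s}$ is
the class $\beta_s$ of the cocycle
\[ (a,b)\mapsto\lambda_a(t_b)^{-1}\,\zeta_s(t_at_bt_{ab}^{-1}).\]
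If the half sum of the positive coroots lies in the coroot lattice, we can take
$a\mapsto t_a$ to be a homomorphism into $G_0$, and then $\beta_s=0$.

On the side of $H$, the Steinberg character satisfies $\br{\mathrm{St}}=0$:
normalise each $J_a$ to fix a vector spanning the line of Borel invariants.
\end{exmp}

Our main result is as follows.

\begin{thm} \label{maint}
There is an $\cA_s$-equivariant bijection $\Uch(H)\rightarrow\cE(G,s)$,
$\psi\mapsto\chi_\psi$, such that
$\langle\chi_\psi,R_y(s)\rangle_G=(-1)^{\ell(w_1)}\langle\psi,R_y(1)\rangle_H$
for all $y\in W_s$, and
\begin{center}
\fbox{$\br{\chi_\psi}=\br{\psi}+\beta_s\qquad\mbox{in }
H^2(\cA_\psi,E^\times).$}
\end{center}
\end{thm}

The new assertion is the boxed identity. The proof occupies the next two
sections and is completed in (\ref{prooft}).

\section{Traces on Soergel bimodules} \label{sec:motives}

Let $R$ be the symmetric algebra of $X(\bT)\otimes E$, with $X(\bT)$ in degree
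$2$. Let $\cS$ be the category of those Soergel $R$-bimodules for $W_s$ which
are concentrated in even degrees. We write tensor products by juxtaposition.
Functors are additive and compatible with shifts, but may be semilinear. Both
$F_1$ and $\cA_s$ act on $R$, the latter by $d_a\otimes\sigma_a$, and so they
act on $\cS$. The next lemma will take care of all questions of coherence for
these actions.

\begin{lem} \label{rigid}
A monoidal self-equivalence $\Psi$ of $\cS$ is isomorphic, by a unique monoidal
isomorphism, to the twist by the automorphism which it induces on
$R=\End^\bullet(R)$.
\end{lem}

\begin{proof}
Let $\Theta=R\otimes_{R^{W_s}}R$ and let $\epsilon\colon\Theta\rightarrow R$ be
the multiplication. We have $\Hom^\bullet(\Theta,B)=B$ for all $B\in\cS$. The
monoidal structure of this identification comes from the unique map
$\Theta\rightarrow\Theta\Theta$ of degree $0$ which is compatible with
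$\epsilon$.

Up to shift, $\Theta$ is the only indecomposable object whose shifts span a
tensor ideal, and $\epsilon$ spans the lowest degree of
$\Hom^\bullet(\Theta,R)$. So there is a unique isomorphism
$\Psi\Theta\cong\Theta$ respecting $\epsilon$. The resulting bijections
$B=\Hom^\bullet(\Theta,B)\rightarrow\Hom^\bullet(\Theta,\Psi B)=\Psi B$ give the
required isomorphism. A monoidal automorphism of the identity functor is
trivial on $R$. By naturality it is trivial on $\Theta$, and then on every $B$.
\end{proof}

\begin{defn} \label{deftrace}
Consider a monoidal category with a monoidal self-equivalence $F$. A
\emph{trace} on it is a linear functor $\cT$ together with natural
isomorphisms, called \emph{commutators},
\[ c_{X,Y}\colon\cT(XY)\rightarrow\cT(Y\,F(X)),\qquad\mbox{such that}\qquad
c_{XY,Z}=c_{Y,ZF(X)}\circ c_{X,YZ}.\]
Morphisms of traces are natural transformations which respect the commutators.
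\end{defn}

\begin{abschnitt} \label{hecke}
We use Beilinson motives with coefficients in $E$, with their six operations
and $\ell$-adic realisations; see \cite{CD}, and \cite{RS}, \cite{SVW} for the
equivariant versions. We write $\langle i\rangle$ for $(i)[2i]$.

Let $\tilde{\bB}\rightarrow\bB$ be the pull-back of the $n$th power map of
$\bT$. The stack $\cX=\bG/\tilde{\bB}$ is a $\bT[n]$-gerbe over $\bG/\bB$; it is
smooth and proper, of dimension $N=|\Phi^+|$. Let $\cH$ be the category of
$\bG$-equivariant constructible motives on $\cX\times\cX$, with the convolution
product. It is the sum of the subcategories ${}_{s'}\cH_{s''}$ given by the
characters of $\bT[n]\times\bT[n]$. This is the motivic form of the monodromic
Hecke category of \cite{LY}.

Let $\Delta_w,\nabla_w\in{}_{ws'}\cH_{s'}$ be the $!$-extension and the
$*$-extension of the rank one Kummer motive, placed in degree $0$, on the orbit
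labelled by $w$. The $\Delta_1$ are the unit objects. For a simple reflection
$r\in W$ we have the following.
\begin{itemize}
\item[(a)] If $\ell(wr)>\ell(w)$, then $\Delta_w\Delta_r\cong\Delta_{wr}$.
\item[(b)] If $r\notin W_{s'}$, set $C_r=\Delta_r$. Then $C_r\cong\nabla_r$ and
$C_rC_r\cong\Delta_1\langle-1\rangle$.
\item[(c)] If $r\in W_{s'}$, the Kummer motive extends to a rank one motive
$C_r$ on the orbit closure. It is an extension of $\Delta_1$ by $\Delta_r$, and
$\Delta_rC_r\cong C_r\langle-1\rangle$.
\end{itemize}
These rank one calculations are in \cite[\S 3]{LY}. They use only the
cohomology of the affine line and the vanishing of the cohomology of a
non-trivial Kummer sheaf on $\mathbb{G}_m$, so they hold for motives.

Let $\cP\subseteq\cH$ be generated by the $\Delta_1\langle i\rangle$ and the
$C_r$ under products, direct sums and direct summands. We call
$\Delta_w\langle i\rangle\in{}_{ws'}\cH_{s'}$ \emph{minimal} if
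$w\Phi_{s'}^+\subseteq\Phi^+$. By (a) and (b), the minimal objects are the
twists of products of objects of type (b). Thus they lie in $\cP$, are
invertible and are closed under products. Their endomorphisms are scalars.
\end{abschnitt}

\begin{lem} \label{soergel}
There is an $E$-linear monoidal equivalence ${}_s\cP_s\simeq\cS$ which is the
identity on $R$.
\end{lem}

\begin{proof}
We compare with the $\ell$-adic category as in \cite{SVW}. The rational
motivic cohomology of $k$ is concentrated in bidegree $(0,0)$. So
$\Hom(\Delta_w,\nabla_{w'}(i)[j])$ vanishes unless $w=w'$ and $j=2i$, and then
it is the degree $2i$ part of $R$. By (\ref{hecke}), a product of objects $C_r$
is an iterated extension of objects $\Delta_w\langle i\rangle$. Dually, it is
an iterated extension of objects $\nabla_w\langle i\rangle$. Hence, for
$K,K'\in\cP$, realisation identifies
$\bigoplus_i\Hom(K,K'\langle i\rangle)\otimes_E\overline{\Q}_\ell$ with the
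graded space of morphisms of $\ell$-adic complexes.

Take the product of the $C_r$ along a reduced expression in $W$ of the longest
element of $W_s$. Restriction to the open orbit is an $E$-valued character of
its endomorphism algebra. Lifting the corresponding idempotent gives a summand
whose realisation is the maximal IC sheaf of \cite[\S 6]{LY}. Let $\Theta$ be
the twist of it whose stalk at $1$ lies in degree $0$, and choose a non-zero
map $\Theta\rightarrow\Delta_1$. The comultiplication of $\Theta$ is determined
by this map, so it is defined over $E$. Thus $\Hom^\bullet(\Theta,-)$ is a lax
monoidal functor from ${}_s\cP_s$ to graded $R$-bimodules.

By \cite[\S\S 7, 8]{LY}, after extension of scalars this functor is monoidal and
fully faithful, and takes the IC sheaves to the indecomposable Soergel
bimodules for $W_s$. These properties descend to $E$.
\end{proof}

\begin{prop} \label{trace}
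There is a trace $\cT_G$ on $(\cS,F_1)$, with values in Chow motives over $k$
with coefficients in $E$ and an action of $G$, with the following properties.
\begin{itemize}
\item[(a)] The indecomposable bimodule labelled by $x\in W_s$ goes to a motive
whose cohomology is, up to shift, the intersection cohomology of the closure of
the Deligne--Lusztig variety $X_{xw_1}$ with coefficients given by $s$. Left
multiplication by $X(\bT)$ acts through the Chern classes of line bundles on
$\bG/\bB$.
\item[(b)] For $a\in\cA_s$ there are natural $\sigma_a$-semilinear isomorphisms
$j_a\colon\cT_G(B)\rightarrow\cT_G(aB)$ which respect the commutators and
satisfy
\[ gj_a=\lambda_a(g)j_ag\quad(g\in G),\qquad j_aj_b=c_G(a,b)j_{ab},\]
where the scalars $c_G(a,b)\in E^\times$ do not depend on $B$.
\item[(c)] Let $a\in\cA_s$ be such that $\sigma_a$ is complex conjugation.
There is a contravariant $E$-linear monoidal self-equivalence
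$B\mapsto B^\dagger$ of $\cS$ which acts on $R$ by $d_a$, and a natural perfect
pairing between $\cT_G(B)$ and $\cT_G(B^\dagger)$. This pairing respects the
commutators, is multiplied by $\lambda_a(g)$ under $g\in G$, and is graded
symmetric up to a sign which does not depend on $B$.
\end{itemize}
There is a similar trace $\cT_H$ for $H$, with $s=1$ and $w_1=1$ in
\textup{(a)}. For this trace, $j_ah=d_a(h)j_a$ and $j_aj_b=j_{ab}$. The functor
$\dagger$ is the same, and the pairing is invariant under $(h,d_a(h))$.
\end{prop}

\begin{proof}
Pull-back along $F$ is a monoidal self-equivalence of $\cH$; we write $F$ for
its inverse. For $K\in\cH$, let $\cT(K)$ be the direct image to a point of the
restriction of $K$ to the graph of $F$. It carries an action of $G$. By base
change and the projection formula,
\[ \cT(KK')=R\Gamma\bigl(\cX^2,K(x,y)\otimes K'(y,Fx)\bigr).\]
Pull-back along the universal homeomorphism $(x,y)\mapsto(y,Fx)$ identifies
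$\cT(K'F(K))$ with this motive. The same description on $\cX^3$ shows that
$\cT$ is a trace.

The duality $\DD=\underline{\Hom}(-,E\langle N\rangle)$ is a contravariant
monoidal involution of $\cP$. It exchanges $s$ and $s^{-1}$ and is trivial on
$R$. The graph of $F$ is transversal to the $\bG$-orbits, so Poincar\'e duality
on $\cX$ gives a perfect symmetric pairing between $\cT(K)$ and $\cT(\DD K)$.
For a product of two objects this is Poincar\'e duality on $\cX^2$, so it
respects the commutators. (The degree $q^N$ of the above homeomorphism is
absorbed when $F\DD\cong\DD F$ is normalised to be monoidal.)

For $K\in\cP$, the motive $\cT(K)$ is a summand of a sum of twists
$\langle i\rangle$ of compactly supported motives of varieties. So is its dual.
Hence it has weight zero in the sense of \cite{Bo}, that is, it is a Chow
motive.

Let $\xi=\Delta_{w_1}\in{}_s\cP_{F(s)}$; this object is minimal. Identify
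${}_s\cP_s$ with $\cS$ and set
\[ \cT_G(B)=\cT(B\xi).\]
The functor $B\mapsto\xi F(B)\xi^{-1}$ acts on $R$ as $F_1$, so
Lemma~\ref{rigid} identifies it with $F_1$. Hence $\cT_G$ is a trace on
$(\cS,F_1)$. Multiplication by $\xi$ takes IC sheaves to IC sheaves, up to
shift, and transversality gives (a).

(b) The group $\cA$ acts monoidally on $\cH$: the Galois group acts on the
coefficients, and $\lambda$ acts by tensoring with the multiplicative local
system $z_\lambda$. This action commutes with $F$. The pull-back of $z_\lambda$
along the Lang map is constant, with $G$ acting by $\lambda$. So we get
$\sigma_a$-semilinear isomorphisms $\cT(K)\rightarrow\cT(aK)$ which respect the
commutators, compose correctly and twist the action of $G$ by $\lambda_a$.

Let $a\in\cA_s$, and let $\eta_a=\Delta_{d_a}\in{}_s\cP_{a(s)}$, a minimal
object. By Lemma~\ref{rigid}, $K\mapsto\eta_a\,a(K)\,\eta_a^{-1}$ is the given
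action of $a$ on $\cS$, compatibly with composition and with $F_1$. Since $d_a$
commutes with $F_1$, there is an isomorphism of minimal objects
$\theta_a\colon\eta_a\,a(\xi)\cong\xi F(\eta_a)$. We define $j_a$ as the
composite
\[ \cT(K\xi)\rightarrow\cT\bigl(a(K)a(\xi)\bigr)\rightarrow
\cT\bigl(a(K)\eta_a^{-1}\xi F(\eta_a)\bigr)\rightarrow
\cT\bigl(\eta_a\,a(K)\eta_a^{-1}\xi\bigr).\]
The second map is given by $\theta_a$ and the third is an inverse commutator.
The identity in Definition~\ref{deftrace} shows that $j_a$ respects
commutators. It also shows that $j_aj_b$ is given by the same construction,
applied to $ab$, the object $\eta_a\,a(\eta_b)$ and the isomorphism composed
from $\theta_a$ and $a(\theta_b)$. This object is isomorphic to a twist of
$\eta_{ab}$, and two isomorphisms between minimal objects differ by a scalar.
Hence $j_aj_b$ is a scalar multiple of $j_{ab}$, and the scalar does not involve
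$K$.

(c) Repeat the construction of $j_a$ with $\DD$ in place of $\sigma_a$, so that
$K^\dagger=\eta_a(z_{\lambda_a}\otimes\DD K)\eta_a^{-1}$. This gives the pairing.
Lemma~\ref{rigid} identifies $B^{\dagger\dagger}$ with $B$, and the statement
that $j_aj_a$ is a scalar becomes the asserted symmetry.

For $H$ we take $s=1$ and $\xi=\Delta_1$, and use the automorphism $d_a$ of
$\bH$ in place of conjugation by $\eta_a$. No choices are involved, so
$j_aj_b=j_{ab}$. By Lemma~\ref{rigid}, the resulting functors $F_1$, $a$ and
$\dagger$ on $\cS$, and all the isomorphisms between their composites, agree
with those obtained from $G$.
\end{proof}

\section{Two-sided cells and local invariants} \label{sec:cells}

We now apply a cohomology theory $\mathsf{H}^*$ with coefficient field $\LL$.
It is either $\ell$-adic cohomology for some $\ell\neq p$, with $\LL=\Q_\ell$,
or crystalline cohomology, with $\LL$ the fraction field of the Witt vectors of
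$k$. We trivialise the Tate twist as an $\LL$-vector space. For
$\chi\in\cE(G,s)$ and $\psi\in\Uch(H)$, set
\[ M_\chi^i(B)=\Hom_G\bigl(V_\chi,\mathsf{H}^{i+\ell(w_1)}(\cT_GB)\bigr),\qquad
M_\psi^i(B)=\Hom_H\bigl(V_\psi,\mathsf{H}^{i}(\cT_HB)\bigr).\]
These are traces with values in graded $E\otimes_\Q\LL$-modules. We extend
them to odd shifts of bimodules by renumbering the degrees. Let $B_x$
($x\in W_s$) be the self-dual indecomposable bimodules.

\begin{abschnitt} \label{lusztig}
In this paragraph and in Theorem~\ref{centre} we fix $\ell\neq p$ and extend
scalars along an embedding $E\subseteq\overline{\Q}_\ell$. We need the following
results of Lusztig \cite[Chap.~2, Theorem~3.8 and Chap.~6]{LuB}. They also hold
for $H$, with $w_1=1$.
\begin{itemize}
\item[(a)] The eigenvalues of the Frobenius of a large finite field $\F_Q$ on
$\mathsf{H}^j(\cT_GB)$ are roots of unity times $Q^{j/2}$.
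\item[(b)] Let $\phi$ run over the $F_1$-stable irreducible characters of $W_s$,
with extensions $\tilde{\phi}$, Hecke algebra characters $\tilde{\phi}_v$ and
almost characters $R_{\tilde{\phi}}$. Then
\[ \sum_i(-1)^{i+\ell(x)+\ell(w_1)}\dim M_\chi^i(B_x)\,v^i=
\sum_\phi\langle\chi,R_{\tilde{\phi}}\rangle_G\,\tilde{\phi}_v(C_x'F_1),\]
where $C_x'$ is the Kazhdan--Lusztig basis element corresponding to $B_x$.
\item[(c)] The $\phi$ with $\langle\chi,R_{\tilde{\phi}}\rangle_G\neq0$ all
belong to a single $F_1$-stable two-sided cell $\cc$ of $W_s$. (We use the cell
modules of the basis $C_x'$.) We then say that $\chi$ belongs to $\cc$.
\end{itemize}
Let $\ab$ be the value of the $\ab$-function on $\cc$, and let $M=M_\chi$ or
$M_\psi$ for a character belonging to $\cc$. By (b), $M(B_z)=0$ for
$z<_{LR}\cc$, and $M(B_x)$ lies in degrees $[-\ab,\ab]$ for $x\in\cc$.

Let $\cJ$ be the semisimple category of direct sums of the $B_x$ with $x\in\cc$.
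For $X,Y\in\cJ$, the product $XY$ is a sum of objects killed by $M$ and of
objects of $\cJ$ shifted by at most $\ab$ in either direction. The perverse
filtration defines the two extreme pieces $X\odot^+Y$ and $X\odot^-Y$ in $\cJ$.
These are Lusztig's truncated convolutions. Writing $M^\pm=M^{\pm\ab}$, we have
\[ M^{\pm2\ab}(XY)=M^{\pm}(X\odot^\pm Y),\]
and similarly for three factors. So $M^\pm$ is a trace on $(\cJ,\odot^\pm)$.

By (b), the dimensions of the $M^+(B_x)$ are given by the leading coefficients
of character values on the coset $W_sF_1$, as in \cite[\S 4]{Ge12}. The leading
coefficients for distinct $\phi$ are orthogonal \cite[Chap.~5]{LuB}. Hence these
dimensions determine all multiplicities $\langle\chi,R_y(s)\rangle_G$.
\end{abschnitt}

\begin{thm}[Lusztig \protect{\cite{Lu17}}; see also \protect{\cite[\S 12]{LY}}]
\label{centre}
The category of traces on $(\cJ,\odot^+,F_1)$ with values in finite-dimensional
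$\overline{\Q}_\ell$-spaces is semisimple. The $M_\chi^+$, for the
$\chi\in\cE(G,s)$ belonging to $\cc$, represent its simple objects, each exactly
once. So do the $M_\psi^+$, for the $\psi\in\Uch(H)$ belonging to $\cc$.
\end{thm}

\begin{rem}
Lusztig states this in terms of twisted centres, and we explain the translation.
For a representation $V$ of $G$, let $\zeta(V)$ be the $!$-image of $V^*$ under
$G\backslash\cX\rightarrow\bG\backslash\cX^2$, $x\mapsto(Fx,x)$. Base change
gives isomorphisms $\zeta(V)K\cong F(K)\zeta(V)$. His theorem says that
truncating $\zeta(V)$ and these isomorphisms to the top degree in $\cc$ gives an
equivalence, covariant in $V^*$, with the $F$-twisted centre.

Let $\langle K_1\cdots K_m\rangle$ be the compactly supported cohomology of
$K_1(x_1,x_2)\otimes\cdots\otimes K_m(x_m,x_1)$ on $\bG\backslash\cX^m$. The
projection formula gives
$\Hom_G(V,\mathsf{H}^*\cT(K))=\langle K\zeta(V)\rangle$. Our commutator is the
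cyclic symmetry of $\langle KK'\zeta(V)\rangle$, followed by the above base
change isomorphism. In top degree, $\langle K_1K_2\rangle$ is a perfect pairing
on semisimple perverse sheaves. It therefore identifies objects of the twisted
centre with traces, and Lusztig's object with $M_\chi^+$. Finally, Lusztig uses
all parameters in the orbit $Ws$ at once. Nothing is lost by restricting to
$s$, because minimal objects are invertible.
\end{rem}

We define the bijection $\psi\mapsto\chi_\psi$ by the condition
$M_{\chi_\psi}^+\cong M_\psi^+$. By (\ref{lusztig}) it satisfies the
multiplicity formula in Theorem~\ref{maint}. In particular,
$\chi_{\mathrm{St}}=\chi_s$.

\begin{lem} \label{indep}
The bijection $\psi\mapsto\chi_\psi$ is $\cA_s$-equivariant. For each of our
cohomology theories, the module $N_\psi$ of morphisms of traces
$M_\psi^+\rightar\!\!\!\phantom{.}\to M_{\chi_\psi}^+$ is free of rank $1$ over
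$E\otimes\LL$.
\end{lem}

\begin{proof}
Decompose all $B_xB_y$ ($x,y\in\cc$) into indecomposables over $E$. The
commutators then have matrix components, which are operators on
$\bigoplus_{x\in\cc}M^+(B_x)$. Let $A$ be the free $E$-algebra on these operators
and on the projections onto the summands. A morphism of traces is the same as a
homomorphism of $A$-modules.

The operators are induced by morphisms of Chow motives. By Katz--Messing
\cite[Theorem~2]{KM}, the trace of an algebraic correspondence on a single
cohomology group is rational, and is the same in $\ell$-adic and crystalline
cohomology. So the characters of our $A$-modules are $E$-valued and do not
depend on the cohomology theory or on the map
$E\otimes\LL\rightarrow\overline{\LL}$. A module of dimension $m$ with
character $\tau$ is absolutely simple if and only if the bilinear form
$\tau(uu')$ on $A$ has rank $m^2$, and it is then determined by $\tau$. So the
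second assertion follows from Theorem~\ref{centre}. By
Proposition~\ref{trace}(b), an element of $\cA_s$ transforms the characters of
$M_\chi^+$ and $M_\psi^+$ by the same rule. This gives the equivariance.
\end{proof}

We now fix $\psi$, write $\chi=\chi_\psi$, and consider
\[ \alpha=\br{\psi}+\beta_s-\br{\chi}\in H^2(\cA_\psi,E^\times).\]
We have to show that $\alpha=0$.

\begin{prop} \label{finite}
For every prime $\ell$, including $\ell=p$, the image of $\alpha$ in
$H^2(\cA_\psi,(E\otimes\Q_\ell)^\times)$ is zero.
\end{prop}

\begin{proof}
For $a\in\cA_\psi$, the rule $f\mapsto j_afJ_a^{-1}$ defines semilinear
isomorphisms $M_\chi(B)\rightarrow M_\chi(aB)$ which respect the commutators.
They compose with cocycle $c_G/c_\chi$. The analogous maps for $M_\psi$ compose
with cocycle $1/c_\psi$. By conjugation, $\cA_\psi$ acts semilinearly on
$N_\psi$, with cocycle $c_Gc_\psi/c_\chi$. Apply this to $\mathrm{St}$ as well,
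and put
\[ P=\Hom_{E\otimes\LL}(N_{\mathrm{St}},N_\psi).\]
The cocycle $c_G$ cancels. By Example~\ref{regular}, $P$ is a free
$E\otimes\LL$-module of rank $1$ on which $\cA_\psi$ acts with a cocycle
representing $\alpha$. For $\ell\neq p$, choosing a generator of $P$ writes this
cocycle as a coboundary.

Now take crystalline cohomology, with its semilinear Frobenius $\varphi$. By
(\ref{lusztig})(a) and \cite{KM}, both $\mathsf{H}^j(\cT_GB)$ and
$\mathsf{H}^j(\cT_HB)$ are isoclinic of slope $j/2$. The operators in the proof
of Lemma~\ref{indep} involve the same Tate twists for $G$ as for $H$. So
$N_\psi$ is a sub-isocrystal of
\[ \bigoplus_{x\in\cc}\Hom_{E\otimes\LL}\bigl(M_\psi^+(B_x),M_\chi^+(B_x)\bigr),\]
and it is isoclinic of slope $\ell(w_1)/2$. The same holds for
$N_{\mathrm{St}}$, so $P$ has slope $0$. Since $k$ is algebraically closed,
$P=P^{\varphi=1}\otimes_{\Q_p}\LL$. The action of $\cA_\psi$ comes from morphisms
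of motives, so it commutes with $\varphi$. Thus it preserves $P^{\varphi=1}$,
which is free of rank $1$ over $E\otimes\Q_p$, and we conclude as before.
\end{proof}

For the real places, let $a\in\cA_\psi$ be such that $\sigma_a$ is complex
conjugation, and fix any embedding of $E$ into $\C$. On $V_\chi$, the map $J_a^2$
is a real scalar; let $\varepsilon(\chi)$ be its sign. If $(\;,\;)$ is an
invariant positive hermitian form, then $(u,J_av)$ is a bilinear form which is
multiplied by $\lambda_a(g)$ under $g\in G$. Since $J_a$ is a multiple of an
anti-unitary map, this form is symmetric if $\varepsilon(\chi)=1$ and
alternating otherwise. In the same way, the sign $\varepsilon(\psi)$ of $J_a^2$
on $V_\psi$ is the symmetry of the bilinear form which is invariant under all
$(h,d_a(h))$.

\begin{prop} \label{real}
We have $\varepsilon(\chi)=\varepsilon(\psi)\,\varepsilon(\chi_s)$.
\end{prop}

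\begin{proof}
We work over $\overline{\Q}_\ell$. On the $\chi$-isotypic part, the pairing of
Proposition~\ref{trace}(c) is the tensor product of the above bilinear form and
a perfect pairing between $M_\chi^i(B)$ and $M_\chi^{-i}(B^\dagger)$. The same
applies to $\psi$. For $B\in\cS$, these pairings satisfy
\begin{equation*}
\langle u,v\rangle_\chi=(-1)^i\epsilon_G\,\varepsilon(\chi)\langle
v,u\rangle_\chi,\qquad
\langle u,v\rangle_\psi=(-1)^i\epsilon_H\,\varepsilon(\psi)\langle
v,u\rangle_\psi,\tag{$*$}
\end{equation*}
with signs $\epsilon_G,\epsilon_H$ which do not depend on $\psi$. For
$M=M_\chi$ or $M_\psi$, they identify $M^-$ with the dual of $M^+$, compatibly
with the commutators. In particular, $M^-$ is simple.

We next construct a second identification, of $M^-$ with $M^+$ itself. Let
$\varrho\in R$ be the sum of the roots in $\Phi_s^+$. It is fixed by $d_a$ and is
an eigenvector for $F_1$. For $g\in R$ of degree $2\ab$, write $g$ for left
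multiplication, and $\hat{g}$ for multiplication in the middle of a product
$XY$. For $X,Y\in\cJ$ and two such elements $g,g'$, consider
\[ g\,\hat{g}'\colon M^{-2\ab}(XY)\rightarrow M^{2\ab}(XY).\]
This map has two properties.
\begin{itemize}
\item[(i)] It is the composite of $g\colon M^-\rightarrow M^+$ with the map
$X\odot^-Y\rightarrow X\odot^+Y$ induced by $\hat{g}'$. For $g'=\varrho^{\ab}$,
the latter is an isomorphism, by the relative hard Lefschetz theorem
\cite[5.4.10]{BBD}.
\item[(ii)] By naturality, the commutator transforms it into
$g'\,\widehat{F_1(g)}$.
\end{itemize}
Take $g=g'=\varrho^{\ab}$. Then (i) and (ii) show that the kernel of
$\varrho^{\ab}\colon M^-\rightarrow M^+$ is stable under the commutators. Suppose
that this kernel is all of $M^-$. By (i) and (ii), every
$g\,\widehat{\varrho^{\ab}}$ is then zero. Each $B_z$ with $z\in\cc$ is a summand
of some $X\odot^+Y$, so by (i) every $g\colon M^-\rightarrow M^+$ is zero. This
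contradicts the hard Lefschetz theorem for the intersection cohomology in
Proposition~\ref{trace}(a), applied to an ample line bundle on the flag variety.
Since $M^-$ is simple and has the same total dimension as $M^+$, we conclude that
$\varrho^{\ab}$ is bijective.

Choose an isomorphism $f\colon M_\psi^+\rightarrow M_\chi^+$. By (i) and (ii),
$f'=\varrho^{-\ab}f\varrho^{\ab}$ is an isomorphism of traces
$M_\psi^-\rightarrow M_\chi^-$; the eigenvalue of $F_1$ on $\varrho^{\ab}$ occurs
on both sides and cancels. The inverse transpose of $f$ is another such
isomorphism. By Schur's Lemma, the two differ by a scalar $\mu\neq0$. So, for
$u\in M_\psi^-(X)$ and $v\in M_\psi^-(X^\dagger)$,
\[ \langle f'u,\varrho^{\ab}f'v\rangle_\chi=\langle f'u,f\varrho^{\ab}v
\rangle_\chi=\mu\,\langle u,\varrho^{\ab}v\rangle_\psi.\]
As $d_a$ fixes $\varrho$, multiplication by $\varrho$ is self-adjoint. We now
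exchange $u$ and $v$ and use $(*)$. This gives
$\epsilon_G\,\varepsilon(\chi)=\epsilon_H\,\varepsilon(\psi)$. The case
$\psi=\mathrm{St}$ shows that $\epsilon_G\epsilon_H=\varepsilon(\chi_s)$.
\end{proof}

\begin{abschnitt} \label{prooft} {\bf Proof of Theorem~\ref{maint}.}
Let $C=\bigoplus_{a\in\cA_\psi}Eu_a$ be the crossed product defined by $\alpha$.
It is a semisimple algebra over the fixed field $K$ of $\cA_\psi$ in $E$. Let
$m=[E:K]$ and $\Lambda'=\Lambda\cap\cA_\psi$. We must find a $C$-module of
dimension $1$ over $E$.

We first check that $\alpha$ vanishes at the infinite places. Embed $E$ into
$\C$. By Proposition~\ref{finite}, the $u_\lambda$ ($\lambda\in\Lambda'$) commute
with each other. So, over $\C$, they can be rescaled to make
$\lambda\mapsto u_\lambda$ a homomorphism. This suffices if $K$ is not real.
Otherwise choose $a\in\cA_\psi$ lying over complex conjugation. We have
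$u_au_\lambda u_a^{-1}=\nu(\lambda)u_\lambda^{-1}$ for a character $\nu$ of
$\Lambda'$, and so $(u_\lambda u_a)^2=\nu(\lambda)u_a^2$. By
Proposition~\ref{real}, all these squares are positive. Thus $\nu=1$, and we can
rescale $u_a$ so that $u_a^2=1$. This splits the cocycle.

Hence, for every place $v$ of $K$, the algebra $C\otimes_KK_v$ has a module which
is free of rank $1$ over $E\otimes_KK_v$. By Galois theory, it then has a simple
factor $M_m(K_v)$.

The group $G/G_0$ acts on $C$ by the automorphisms
$u_a\mapsto\lambda_a(g)u_a$. The centre of $C$ is contained in
$\bigoplus_{\lambda\in\Lambda'}Eu_\lambda$, so the fixed points of $G/G_0$ on the
centre are just $K$. Thus $G/G_0$ permutes the simple factors of
$C\otimes_KK_v$ transitively, and they are all isomorphic to $M_m(K_v)$. So the
centre of $C$ splits completely at every place, and is therefore a product of
copies of $K$. By the Hasse principle for central simple algebras, $C$ is a
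product of copies of $M_m(K)$. A simple $C$-module has dimension $m$ over $K$,
hence dimension $1$ over $E$. Thus $\alpha=0$. \qed
\end{abschnitt}

\section{The classes of the unipotent characters} \label{sec:unip}

We now evaluate $\br{\psi}$. Unipotent representations factor through the adjoint
group, so we may assume that $\bH=\prod_j\bH_j$ is a product of adjoint groups
which are simple over $\F_q$. Then $\psi$ is a product of characters $\psi_j$.

\begin{abschnitt} \label{data}
Consider one factor $\bH_j$. Let $m$ be the number of components of its Dynkin
diagram and set $q_j=q^m$. Write $F_1=fF_0$, where $F_0$ is the split Frobenius
map and $f$ is a pinned automorphism, of order $\delta$ say. The pinned
automorphisms which commute with $F_1$ form a group
$\Omega=\langle f\rangle\times\Omega_0$. If $\delta=m$ (``untwisted'' case), then
$\Omega_0$ is the group of graph automorphisms of one component, acting
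diagonally. Otherwise (``twisted'' case), $\Omega_0=1$.

Let $\cA_j$ be the stabiliser of $\bH_j$ in $\cA_\psi$. Let
$\kappa_j\colon\cA_j\rightarrow\Z/\delta\Z$ be defined by
$d_a\in f^{\kappa_j(a)}\Omega_0$. In the untwisted cases of type $A_k$ ($k\geq2$)
or $E_6$, let $\gamma_j\colon\cA_j\rightarrow\Omega_0=\Z/2\Z$ be the other
projection. In all other cases set $\gamma_j=0$.

Let $(\bL,\psi_0)$ be the cuspidal support of $\psi_j$, where $\bL$ is a standard
Levi subgroup. Let $r(\psi_j)$ be the semisimple $\F_q$-rank of $\bL$, and put
$r(\psi)=\sum_jr(\psi_j)$. Let $\omega_j$ be an eigenvalue of $F_1^\delta$ on the
$\psi_0$-part of the cohomology of a Deligne--Lusztig variety of $\bL$. It is
well defined up to integral powers of $q^\delta$; see \cite[3.9]{Lu78}. Finally,
let $a_j$ and $A_j$ be the valuation and the degree of $\psi_j(1)$ as a polynomial
in $q_j$.

Given a homomorphism $\kappa\colon\cA_j\rightarrow\Z/\delta\Z$ and an invariant
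element $\omega\in E^\times$, we denote by $(\kappa,\omega)$ the usual cyclic
class. Its cocycle takes the value $\omega$ if the representatives of $\kappa(a)$
and $\kappa(b)$ in $[0,\delta)$ add up to at least $\delta$, and the value $1$
otherwise. We regard $\fD$ as a class on $\cA$ by inflation.
\end{abschnitt}

The cuspidal case of the next result combines the arguments of \cite{Oh96},
\cite{Lu02}, \cite{Ge03} with the method used by Dudas--Malle \cite{duma} for the
fields of values of extended characters.

\begin{prop} \label{unip}
In $H^2(\cA_j,E^\times)$ we have
\[ \br{\psi_j}=r(\psi_j)\,\fD+(\kappa_j,\omega_j)+
\bigl(\gamma_j,q_j^{a_j+A_j}\bigr).\]
\end{prop}

\begin{proof}
By the classification of unipotent characters, $\bL$ and $\psi_0$ are stable under
$\Omega$, and $\cA_j$ fixes $K_0=\Q(\psi_0)$. Let $L=\bL^{F_1}$. There is an
element $y$ of the Weyl group of $\bL$ with
\[ \langle\psi_0,R_y(1)\rangle_L=\pm1;\]
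see \cite[\S 2]{Lu02}, \cite{Oh96}, \cite{Ge03}. We may assume that $\Omega_0$ fixes
$y$. Indeed, in types $D_4$ and $E_6$ we take a bipartite Coxeter element. In type
$D_{t^2}$, the element $y$ has negative cycles of lengths $1,3,\ldots,2t-1$, so it
commutes with the sign change on its cycle of length $1$. (If $m>1$, we take $y$ in
one component.)

{\em Step 1. We have $[\psi_0]=r(\psi_j)\fD$ over $K_0$.} The character $R_y(1)$ is
an integral combination of the intersection cohomology groups $IH^i(\bar{X}_x)$ for
$\bL$. So the multiplicities of $\psi_0$ in these groups have greatest common divisor
$1$. The degrees $i$ in which $\psi_0$ occurs all have the same parity
\cite[6.19]{LuB}. If $x$ is minimal such that $\psi_0$ occurs, then $i=\ell(x)$ and
$x$ is elliptic. Hence $i\equiv r(\psi_j)\bmod2$.

For $\ell\neq p$, the module $IH^i$ is defined over $\Q_\ell$. Its crystalline version
is isoclinic of slope $i/2$; consider the morphisms to it from the simple isocrystal of
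that slope. For even $i$, they form a $\Q_pL$-module with the character of $IH^i$. For
odd $i$, they form a $\Q_pL$-module with twice that character and with a commuting
action of the quaternion division algebra over $\Q_p$. Finally, Poincar\'e duality and
the hard Lefschetz theorem give a non-degenerate invariant form of symmetry $(-1)^i$ on
$IH^i$. So $[\psi_0]$ and $r(\psi_j)\fD$ have the same local invariants.

{\em Step 2. We have $\br{\psi_0}=[\psi_0]+(\kappa_j,\omega_j)$.} Let $A_0$ be the
simple factor of $K_0L$ belonging to $\psi_0$. The group
$\tilde{\Omega}=\langle F_0^*\rangle\times\Omega_0$ acts on $H_c^*(X_y)$ and normalises
the action of $L$, with $F_0^*$ inducing $f$. For $g\in\tilde{\Omega}$, choose
$u_g\in A_0^\times$ which induces the same automorphism of $A_0$. Then $g$ acts on the
$\psi_0$-part of $H_c^i(X_y)$ as $u_g\otimes N_{g,i}$, where $N_{g,i}$ acts on the
multiplicity space. Put $N(g)=\prod_i\det(N_{g,i})^{(-1)^i}$.

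If $g$ involves a non-negative power of $F_0^*$, the Lefschetz numbers of all $hg^e$
($h\in L$, $e\geq0$) are integers. Hence
$\sum_i(-1)^i\operatorname{tr}(N_{g,i}^e)\in K_0$ for all $e$, and so $N(g)\in K_0$.
Taking products and inverses, we get $N(g)\in K_0$ for all $g$. The multiplicity space
has Euler characteristic $\pm1$. So there is a unique rescaling of $u_g$ by
$K_0^\times$ for which $N(g)=1$, and then $g\mapsto u_g$ is a homomorphism.

The kernel of $\tilde{\Omega}\rightarrow\Omega$ is generated by
$(F_0^*)^\delta=(F_1^*)^\delta$. Our homomorphism sends it to $\omega_j$ times a power
of $q^\delta$. Now we can take for $J_a$ the product of $u_g$, where $g$ lifts $d_a$,
with a $\sigma_a$-semilinear map commuting with $A_0$. This proves the claim.

{\em Step 3. Harish-Chandra induction.} The maps $J_a$ for $\psi_0$ induce maps on
$R_L^{H_j}(V_{\psi_0})$ with the same cocycle. The endomorphism algebra of this module
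is an Iwahori--Hecke algebra \cite[3.25, 3.26]{Lu78}. Its standard generators are
determined by their supports and their eigenvalues, so the $J_a$ permute them according
to the action of $\Omega$ on the relative Dynkin diagram. Thus
$\br{\psi_0}=\br{\psi_j}+\br{\phi}$, where $\br{\phi}$ is the analogous class of the
simple module $\phi$ of the Hecke algebra which corresponds to $\psi_j$.

The module $\phi$ can be realised over its field of values \cite[\S 9.3]{gepf}. So
$\br{\phi}=0$ if $\Omega$ acts trivially on the relative diagram. The remaining cases
are untwisted: the principal series in types $A$, $D$, $E_6$, and the $D_4$-series in
type $E_6$.

In type $D$, the semidirect product of the Hecke algebra with a group of graph
automorphisms of order $2$ or $6$ is a Hecke algebra of type $B$ or $F_4$, with
parameters $1$ and $q_j$. It is split over $\Q$, again by \cite[\S 9.3]{gepf}. So $\phi$
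extends over $\Q$ to its stabiliser, which has order $1$, $2$ or $6$. Thus
$\br{\phi}=0$.

For the principal series in types $A$ and $E_6$, the graph automorphism is conjugation by
$T_{w_0}$. The element $T_{w_0}^2$ acts on $\phi$ as the scalar
$q_j^{2\ell(w_0)-a_j-A_j}$; see \cite[\S\S 9.2, 9.4]{gepf}. So
$\br{\phi}=(\gamma_j,q_j^{a_j+A_j})$, and this class is its own negative. For the
$D_4$-series in type $E_6$, the Hecke algebra has type $A_2$ and parameter $q_j^4$. The
same argument gives $\br{\phi}=0$, in agreement with the fact that $a_j+A_j$ is even in
this series.
\end{proof}

\begin{cor} \label{formula}
For every $\psi\in\Uch(H)$ we have
\[ \br{\chi_\psi}=\beta_s+r(\psi)\,\fD+\sum_j\cores_{\cA_j}^{\cA_\psi}
\Bigl((\kappa_j,\omega_j)+\bigl(\gamma_j,q_j^{a_j+A_j}\bigr)\Bigr),\]
where $j$ runs over representatives of the $\cA_\psi$-orbits on the factors of $\bH$.
With Lemma~\ref{endo}, this determines the field of values and the Brauer class of every
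irreducible character of $G_0$.
\end{cor}

\begin{proof}
We can choose $J_a$ to be a tensor product of semilinear maps between the $V_{\psi_j}$.
On one orbit of factors, these maps define a cocycle with values in $\prod_jE^\times$,
which corresponds to $\br{\psi_j}$ under Shapiro's Lemma. Multiplying its components is
the corestriction map. Also $\cores(\fD)=[\cA_\psi:\cA_j]\,\fD$. Now use
Theorem~\ref{maint} and Proposition~\ref{unip}.
\end{proof}

For $\bG_0=\bG$, this is the formula of the introduction.

\begin{rem} \label{values}
The eigenvalues $\omega_j$ are known; see \cite[Chap.~11]{LuB}, \cite[Chap.~4]{GMbook}
and \cite{duma}. Let $r=r(\psi_j)$. In classical types, up to powers of $q^\delta$, they
are as follows.
\[ \begin{array}{c|ccccc}
\mbox{type} & A & {}^2\!A & B,\,C & D & {}^2\!D\\ \hline
\omega_j & 1 & (-q_j)^r & (-1)^{r/2} & (-1)^{r/4} & 1
\end{array}\]
In type ${}^3\!D_4$ we have $\omega_j=\pm1$. In type ${}^2\!E_6$, $\omega_j$ is
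$(-q_j)^r$ times a cube root of unity. The rank $r$ can be odd only in types ${}^2\!A$
and ${}^2\!E_6$, or when the cuspidal support has type $E_7$.
\end{rem}

\begin{exmp} \label{spin9}
Let $q\equiv3\bmod4$ and $\bG=\bG_0=\mathrm{GSpin}_9$. In the dual group
$\mathrm{CSp}_8$, let $s$ have multiplier $-1$ and eigenvalues $\pm\sqrt{-1}$, each with
multiplicity $4$. Then $H$ has type $B_2(q^2)$; let $\psi$ be its cuspidal unipotent
character. We have $\beta_s=0$, $r(\psi)=2$ and $\omega=-1$. The automorphism $d_a$
exchanges the two components exactly when $\sigma_a$ moves $\sqrt{-1}$. Hence $\chi_\psi$
is rational-valued, and $[\chi_\psi]$ is the class of Hamilton's quaternions
$(-1,-1)_\Q$. It is ramified at $2$ and $\infty$, and not at $p$.
\end{exmp}

\begin{exmp} \label{spin7}
Let $q\equiv3\bmod4$, $\bG=\mathrm{GSpin}_7$ and $\bG_0=\mathrm{Spin}_7$. Take
$s\in\mathrm{Sp}_6$ with $s^2=-1$. Then $H$ has type ${}^2\!A_2(q)$; again let $\psi$ be
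cuspidal. We have $\cA_\psi=\Z/2\Z\times\Gal(E/\Q)$ and $\kappa=\kappa'+\kappa''$, where
$\kappa'$ is the first projection and $\kappa''$ is the character of $\Q(\sqrt{-1})$. Now
$\beta_s=0$ and $(\kappa'',-q)=\fD$, so $\br{\chi_\psi}=(\kappa',-q)$. The crossed
product is a full matrix algebra over $\Q(\sqrt{-q})$. Thus $\chi_\psi$ restricts to a
sum of two characters of $\mathrm{Spin}_7(q)$, each with field of values
$\Q(\sqrt{-q})$ and Schur index $1$.
\end{exmp}

\section{Groups of type $G_2$, $F_4$ and $E_8$} \label{sec:exc}

The terms in Corollary~\ref{formula} often cancel. We show this for the three types with
trivial centre. For $G_2(q)$ compare \cite{Oh85}; for $F_4(q)$ and $E_8(q)$, the
statement at the real places is due to Trefethen and Vinroot \cite{TV}.

\begin{thm} \label{exc}
Let $G$ be $G_2(q)$, $F_4(q)$ or $E_8(q)$, and let $\chi=\chi_\psi\in\Irr(G)$. If the
cuspidal support of $\psi$ is not of type $E_7$, then $\chi$ has Schur index $1$.
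Otherwise $[\chi]$ is the image of $\fD$. In that case the Schur index is $2$ if
$\Q(\chi)$ has odd local degree at $p$, and is $1$ if this degree is even.
\end{thm}

We first need a lemma. For a prime $\ell$ and a unit $x$ of $\Z/n\Z$, let $x_\ell$ be the
unit which equals $x$ on the $\ell$-primary part and $1$ on the other primary parts.

\begin{lem} \label{multi}
Let $\Sigma$ be a multiset of non-zero elements of $\Z/n\Z$, of odd cardinality and with
sum $0$. There is no unit $x$ such that $x\Sigma=\Sigma$ and $x_\ell\Sigma=-\Sigma$. In
particular, $\Sigma\neq-\Sigma$.
\end{lem}

\begin{proof}
Suppose that $x$ exists. Then $\Sigma$ is stable under $-x_\ell$ and $-xx_\ell^{-1}$.
Suitable odd powers $u,u'$ of these generate a $2$-group. Here $u'$ is $-1$ on the
$\ell$-primary part and $u$ is $-1$ on its complement. So the only possible non-zero
fixed point of this group is $n/2$. As $|\Sigma|$ is odd, $n/2$ has odd multiplicity in
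$\Sigma$. Counting orbits again, we see that an odd number of members of $\Sigma$ have a
$2$-primary component of order $2$. The $2$-primary components of larger order cancel in
pairs, because one of $u,u'$ negates them. So the sum is not $0$, a contradiction.
\end{proof}

\begin{abschnitt} {\bf Proof of Theorem~\ref{exc}.}
We have $\Lambda=1$ and $\beta_s=0$. At most one component of $\Phi_s$ is not of type
$A$. In types $A_1$ and $A_3$, twisted or not, $r(\psi_j)=0$ and $a_j+A_j$ is even. So, by
Remark~\ref{values}, apart from the term $\fD$ for cuspidal support $E_7$, only factors of
type $A_2$, $A_4,\ldots,A_8$ or $E_6$ can contribute. The contribution of such a factor is
the corestriction of a multiple of
\[ b=(\gamma,q^m)\quad\mbox{(untwisted case)},\qquad
b=\fD+(\kappa,-q^m)\quad\mbox{(twisted case)}.\]
We shall show that $b=0$. The last assertion of the theorem then follows because
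$\Q(\chi)$ contains $\sqrt{-q}$ in the exceptional case, and so has no real place.

View $s$ as a homomorphism from the coroot lattice to $\Z/n\Z$. Let $\Gamma$ be the group
of units $x$ such that $xs\in Ws$ and $d_x$ stabilises our factor. Then $b$ is defined over
the subfield $K'$ of the $n$th cyclotomic field fixed by $\Gamma$. Since $\bG$ is split,
$q\in\Gamma$ and $d_q$ acts on the diagram as $f^{\pm1}$. Note that $2b=0$.

{\em The place $p$.} Write $q=p^\nu$ and let $e$ be the order of $p$ modulo $\Gamma$. This
is the local degree of $K'$ at $p$, and it divides $\nu$. In the untwisted case, the local
invariant of $b$ is $m\nu\gamma(p^e)/2=me\gamma(q)/2=0$ in $\Q/\Z$. In the twisted case,
the invariant of $(\kappa,-q^m)$ is $m\nu\kappa(p^e)/2m=e\kappa(q)/2=e/2$. This cancels
the invariant of $\fD$.

{\em A multiset.} Let $C$ be the coroot system of one component of our factor, with a
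numbering of its diagram. Let $\Sigma_i$ be the set of coroots of $\bG$ whose orthogonal
projection to the span of $C$ is the $i$th fundamental weight of $C$. If there are two
root lengths, we keep only the short coroots. In each case, the following multiset has odd
cardinality, and its sum lies in the lattice spanned by $C$.
\[ \begin{array}{ll|lc}
\bG & C & \mbox{multiset} & \mbox{cardinality}\\ \hline
G_2 & A_2 & 3\Sigma_1 & 3\\
F_4 & A_2 & \Sigma_1 & 3\\
E_8 & A_2 & \Sigma_1 & 27\\
E_8 & A_4 & \Sigma_2 & 5\\
E_8 & A_{k-1}\subseteq A_8,\ 6\leq k\leq9 & \Sigma_2+(k-6)\Sigma_3 & 3\\
E_8 & A_7\subseteq E_7 & \Sigma_2+\Sigma_4 & 3\\
E_8 & E_6 & \Sigma_1 & 3
\end{array}\]
For $C\subseteq A_8$, this is read off from the model of $E_8$ whose roots are $e_i-e_j$
and $\pm(e_i+e_j+e_l)$ in $\Z^9/\Z(1,\ldots,1)$, with $C$ on the first $k$ coordinates. For
example, if $k\geq6$ then $\Sigma_2=\{e_1+e_2+e_l\mid l>k\}$, and if $k\geq7$ then
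$\Sigma_3=\{e_1+e_2+e_3\}$. The other rows come from the subsystems $A_2\subseteq G_2$,
$A_2\times A_2\subseteq F_4$, $A_7\times A_1\subseteq E_8$ and
$E_6\times A_2\subseteq E_8$.

These coroots neither belong to $C$ nor are orthogonal to it, so $s$ does not vanish on
them. Their images under $s$ thus form a multiset $\Sigma$ as in Lemma~\ref{multi}. Let
$x\in\Gamma$. If $d_x$ fixes the diagram of $C$ pointwise, then $x\Sigma=\Sigma$. If $d_x$
induces the graph automorphism of $C$, then $x\Sigma=-\Sigma$, because that automorphism is
minus the longest element of the Weyl group of $C$, which fixes $s$.

{\em The places $\ell\neq p$.} Let $x=q^m$ in the untwisted case and $x=-q^m$ in the twisted
case. Then $x\Sigma=\Sigma$. Let $h$ be the local degree of $K'$ at $\ell$. By local class
field theory, $x_\ell^h\in\Gamma$, and the local invariant of $b$ is given by the value of
$\gamma$ or $\kappa$ on this element. Suppose that it is not zero. In the twisted case,
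$\kappa(x_\ell^h)=m$, so $x_\ell^h\Sigma=-\Sigma$. In the untwisted case, $m$ must be odd,
so $x_\ell^{hm}\Sigma=-\Sigma$. Both contradict Lemma~\ref{multi}.

{\em The real places.} We may assume that $-1\in\Gamma$. The untwisted case is clear since
$q^m>0$. In the twisted case, $\kappa(-1)$ is $0$ or $m$. It is not $0$, because
$\Sigma\neq-\Sigma$. So $(\kappa,-q^m)$ and $\fD$ both have invariant $1/2$, and they cancel.

Thus all local invariants of $b$ vanish, and $b=0$. \qed
\end{abschnitt}

\end{document}
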